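\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\He}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}

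\title[Equidistribution in geodesic tubes]{Planck-scale equidistribution of Hecke--Maass forms in geodesic tubes and mixed moments of $L$-functions and periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $L^2$-mass of Hecke--Maass cusp forms for $\SL(2,\ZZ)$ near an arbitrary geodesic segment. Assuming the Generalized Riemann Hypothesis (GRH), we prove that the mass equidistributes in every tube around such a segment as soon as the width of the tube is large compared with the wavelength. This range is best possible. We also show that the $L^2$-norms on all geodesic segments in a compact set are uniformly bounded, and we find the sharp constant. The Ramanujan conjecture is not assumed. The main input is a logarithmic saving in a mixed moment of triple product $L$-functions and geodesic periods.
\end{abstract}

\maketitle
\tableofcontents

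\section{Introduction}

A basic question of arithmetic quantum chaos is how small a set can be and still receive its share of the mass of an eigenfunction. Let $\HH$ be the upper half plane with the measure $\mathrm{d}\mu=y^{-2}\dd x\dd y$, let $\Gamma=\operatorname{PSL}(2,\ZZ)$, and put $\XX=\Gamma\backslash\HH$. We fix an orthonormal basis $\{\phi_j\}$ of real Hecke--Maass cusp forms, with Laplace eigenvalues $\frac14+t_j^2$. Throughout, $\phi$ is a member of this basis and $T$ is its spectral parameter. Thus $\phi$ oscillates at the \emph{Planck scale} $1/T$.

The quantum unique ergodicity (QUE) theorem of Lindenstrauss \cite{Li} and Soundararajan \cite{So2} says that
\begin{equation}\label{QUE}
\frac{1}{\mu(B)}\int_B\phi^2\dd\mu\longrightarrow\frac3\pi\qquad(T\to\infty)
\end{equation}
for every fixed ball $B$. Young \cite{Y} studied \eqref{QUE} for thin sets. Under the Generalized Lindel\"of Hypothesis (GLH) he proved it for balls of radius at least $T^{-1/3+\eps}$. Also under GLH, Humphries \cite{Hu} reached the radius $T^{-1+\eps}$ for almost every centre, and he showed that \eqref{QUE} can fail for particular balls within a logarithmic factor of the Planck scale.

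The thinnest sets of interest are curves. For a unit geodesic segment $\ell$, the general bound of Burq--G\'erard--Tzvetkov \cite{BGT} is $\|\phi\|_{L^2(\ell)}\ll T^{1/4}$; see also Reznikov \cite{Re}. On compact arithmetic surfaces Marshall \cite{Ma} proved
\[
\|\phi\|_{L^2(\ell)}\ll T^{3/14+\eps}
\]
uniformly in $\ell$, and he lowered the exponent under hypotheses on the size of the Hecke eigenvalues. Hou--Huang \cite{HH} have related microlocal estimates. These results come from amplification, which gives upper bounds and loses at least a factor $T^\eps$.

More is known for geodesics that are themselves arithmetic. On the imaginary axis, Ghosh--Reznikov--Sarnak \cite{GRS} proved the bound $T^\eps$. Under GLH, Sun--Zhang \cite{SZ} recently proved Young's conjecture that
\begin{equation}\label{axis}
\int_a^b\phi(iy)^2\frac{\mathrm{d}y}{y}\longrightarrow\frac6\pi\log\frac ba
\end{equation}
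for even $\phi$. They also report a method of Humphries for closed geodesics and for rational vertical geodesics. Lee \cite{Lee} obtained a lower bound of the right order for the mass of vertical rectangles of width at least $T^{-1+\eps}$. These arguments use the Fourier expansion at the cusp or a period formula, and neither is adapted to a general geodesic.

\subsection{The equidistribution problem for geodesic tubes}
Let $\ell\subset\HH$ be a geodesic segment of length $|\ell|$. The tube $\cT_w(\ell)$ is the set of points reached from $\ell$ by moving a distance at most $w$ in a perpendicular direction. Its area is $2|\ell|\sinh w$. Young's estimate \cite[Proposition 5.1]{Y} gives \eqref{QUE} for $B=\cT_w(\ell)$ under GLH when $w\ge T^{-1/2+\eps}$. Our main result covers every width above the Planck scale.

\begin{theorem}\label{thm-tube}
Assume GRH. Let $\Omega\subset\HH$ be compact and let $c>0$. Then
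\[
\frac{1}{\mu(\cT_w(\ell))}\int_{\cT_w(\ell)}\phi^2\dd\mu=\frac3\pi+o(1)\qquad\text{as } wT\to\infty,
\]
uniformly for $0<w\le1$ and for all geodesic segments $\ell\subset\Omega$ with $|\ell|\ge c$.
\end{theorem}

There are no exceptional forms and no exceptional geodesics, and $wT$ may grow arbitrarily slowly.

\begin{remark}
The condition $wT\to\infty$ cannot be removed; see Appendix \ref{app}. By the result of Humphries quoted above, the corresponding statement for balls is false.
\end{remark}

\subsection{Applications to restriction norms}
The same argument controls the mass on the segment itself.

\begin{theorem}\label{thm-res}
Assume GRH, and let $\Omega\subset\HH$ be compact. As $T\to\infty$ we have
\[
\int_\ell\phi^2\dd s\le\frac6\pi|\ell|+o(1),
\]
uniformly for all geodesic segments $\ell\subset\Omega$. Equality holds if $\phi$ is even and $\ell$ lies on the imaginary axis.
\end{theorem}

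The case of equality is \eqref{axis}, so the new point is that no geodesic asymptotically carries more mass than the axis of symmetry. We obtain asymptotic formulas for the Kakeya--Nikodym norm of \cite{Bo,Sog} and for the maximal restriction norm.

\begin{corollary}
Assume GRH. Let $\Omega$ be a compact set containing a unit segment of the imaginary axis, and let $\ell$ run over the unit geodesic segments in $\Omega$. Then
\[
\sup_\ell\int_{\cT_{T^{-1/2}}(\ell)}\phi^2\dd\mu\sim\frac6\pi T^{-1/2}.
\]
Moreover $\sup_\ell\|\phi\|_{L^2(\ell)}\to\sqrt{6/\pi}$ as $T\to\infty$ through even forms.
\end{corollary}

\begin{remark}
We do not determine the limit of $\int_\ell\phi^2\dd s$ for a general $\ell$. It depends on the correlation between $\phi$ and its reflection in $\ell$, and this term averages out in a tube.
\end{remark}

\subsection{A mixed moment of $L$-functions and periods}
We use the Fermi coordinates
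\[
z(s,r)=e^s\Big(\tanh r+\frac{i}{\cosh r}\Big),\qquad s,r\in\RR,
\]
in which $r$ is the signed distance to the imaginary axis. Fix a compact set $\mathcal G\subset\SL(2,\RR)$ and a nonnegative $f\in C_c^\infty(\RR^2)$. For $g\in\mathcal G$ and $0<w\le1$, define functions on $\HH$ and on $\XX$ by
\begin{equation}\label{psi}
\psi(gz(s,r))=\frac1wf\Big(s,\frac rw\Big),\qquad\Psi(z)=\sum_{\gamma\in\Gamma}\psi(\gamma z).
\end{equation}
Theorems \ref{thm-tube} and \ref{thm-res} are deduced from the following statement, which passes the width $T^{-1/2}$ by a small power of $\log T$.

\begin{theorem}\label{thm-smooth}
Assume GRH. There is an absolute constant $\delta>0$ such that, with $w_0=T^{-1/2}(\log T)^{-\delta}$, we have
\[
\int_\HH\psi\,\phi^2\dd\mu=\frac3\pi\int_\HH\psi\dd\mu+O\big((\log T)^{-\delta}\big)
\]
uniformly for $g\in\mathcal G$ and $w_0\le w\le1$.
\end{theorem}

This in turn rests on a moment estimate. Put
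\[
L_j=L(\tfrac12,\phi_j)L(\tfrac12,\Sym^2\phi\times\phi_j),\qquad
\cR_j=\frac{L_j}{L(1,\Sym^2\phi)^2L(1,\Sym^2\phi_j)}.
\]
These numbers are nonnegative (see \S\ref{ss-watson}).

\begin{theorem}\label{thm-moment}
Assume GRH. There is an absolute constant $\delta>0$ such that for $T^{1/3}\le R\le T^{2/3}$, $0<w\le T^{-2/5}$ and $g\in\mathcal G$ we have
\begin{align}
\sum_{t_j\le R}\cR_j&\ll R^2(\log T)^\eps,\label{first}\\
\sum_{t_j\le R}\cR_j^{1/2}\,|\langle\Psi,\phi_j\rangle|&\ll Rw^{-1/2}(\log T)^{-5\delta}.\label{mixed}
\end{align}
\end{theorem}

Since $\|\Psi\|_2\ll w^{-1/2}$, the bound \eqref{mixed} saves a power of $\log T$ over the Cauchy--Schwarz inequality.

We bound the central values by Soundararajan's method \cite{So1}. Its use to gain a logarithm in an equidistribution problem is due to Lester--Radziwi{\l}{\l} \cite{LR} and Blomer--Brumley \cite{BB}, and Hua--Huang--Li \cite{HHL} applied it to the values $L_j$. See \cite{BB,NT} for other ways of reducing the dependence on the Ramanujan conjecture. In those papers both factors of the moment are $L$-values. In \eqref{mixed} the second factor is a period over a thickened piece of an arbitrary geodesic, and it has no Euler product.

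\subsection{Ideas of proofs}
By the spectral decomposition and Watson's formula, the error in Theorem \ref{thm-smooth} is essentially bounded by
\[
\Big(\frac wT\Big)^{1/2}\sum_{t_j\le1/w}\cR_j^{1/2}\,|\langle\Psi,\phi_j\rangle|.
\]
At $w=T^{-1/2}$ the Cauchy--Schwarz inequality just fails to make this small. We show that the two factors live on different sets of $j$. When $j$ is weighted by $\cR_j$, the Hecke eigenvalue $\lambda_j(p)$ has mean about $\lambda(p)^2/\sqrt p$, where $\lambda(p)$ is the eigenvalue of $\phi$. When $j$ is weighted by $|\langle\Psi,\phi_j\rangle|^2$, a count of Hecke returns shows that the bias is at most $2/\sqrt p$, whatever the geodesic. A positive proportion of primes satisfy $\lambda(p)^2\ge9/4$, and these primes separate the two weights.

To descend from $w_0$ to the Planck scale we take a Fourier transform along the geodesic. Waves that cross the geodesic transversally have a nearly conserved energy, so their mass in a thin tube is determined by their mass in a fixed tube, where QUE applies. This is a form of the Rellich identity argument of Christianson--Toth--Zelditch \cite{CTZ}. The difficulty lies with the nearly tangent waves. Theorem \ref{thm-smooth} shows that at width $w_0$ the transversal waves already account for all the mass. Because $w_0=o(T^{-1/2})$, the tangent waves cannot focus any further inside this tube. That $T^{-1/2}$ is the relevant width for restriction problems goes back to Bourgain \cite{Bo} and Sogge \cite{Sog}.

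\subsection{Plan for this paper}
Section \ref{sec2} collects the results that we quote. In \S\ref{sec3} we derive Theorem \ref{thm-smooth} from Theorem \ref{thm-moment}, and in \S\ref{sec4} we derive Theorems \ref{thm-tube} and \ref{thm-res} from Theorem \ref{thm-smooth}. Theorem \ref{thm-moment} is proved in \S\ref{sec5}. Appendix \ref{app} treats tubes of width comparable to $1/T$.

\medskip
\noindent\textbf{Notation.} The parameter $T$ is always large. The letter $p$ denotes a prime, and $\eps>0$ is a small number that may change from line to line. Implied constants may depend on $\eps$, on $\mathcal G$ and on fixed test functions, but never on $\phi$, $g$, $w$ or $R$.

\section{Preliminaries}\label{sec2}

\subsection{Automorphic forms}
Let $M_n$ be the set of integral $2\times2$ matrices of determinant $n$. The Hecke operators
\[
\He_nF(z)=n^{-1/2}\sum_{\gamma\in\SL(2,\ZZ)\backslash M_n}F(\gamma z)
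\]
are bounded and self-adjoint on $L^2(\XX)$, and $\He_m\He_n=\sum_{d\mid(m,n)}\He_{mn/d^2}$. Their eigenvalues on $\phi$ and $\phi_j$ are $\lambda(n)$ and $\lambda_j(n)$. If $\alpha_p^{\pm1}$ are the Satake parameters of $\phi$, we put $a(p^m)=\alpha_p^m+\alpha_p^{-m}\in\RR$, and we define $a_j(p^m)$ likewise. For a given $j$, let $\beta_p$ be the largest modulus of a Satake parameter of $\phi$ or $\phi_j$ at $p$. By Kim--Sarnak \cite[Appendix 2]{Kim},
\begin{equation}\label{KS}
1\le\beta_p\le p^{7/64}.
\end{equation}

The lifts $\Sym^m\phi_j$ with $m\le4$ are automorphic \cite{GJ,KS1,Kim}. They are cuspidal by the criteria of \cite{GJ,KS2}, because in level one a self-twist would be by an everywhere unramified Dirichlet character. By GRH we mean the Riemann hypothesis for $\zeta(s)$ and for the standard and Rankin--Selberg $L$-functions of these lifts. It implies GLH for the same functions. Together with the lower bound $L(1,\Sym^2\phi_j)\gg t_j^{-\eps}$ of \cite{HL}, this gives
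\begin{equation}\label{GLH}
\cR_j\ll T^\eps\qquad(t_j\le T).
\end{equation}

Suppose that $F(j)=\sum_{n\le N}c_n\lambda_j(n)$ with real $c_n$. Then $F$ is a polynomial in the variables $\lambda_j(p)$. We write $\EE$ for the expectation when these variables are replaced by independent random variables $2\cos\theta_p$ with the Sato--Tate law. The $\lambda_j(n)$ then become orthonormal, so $\EE F^2=\sum c_n^2$. The spectral large sieve \cite[Theorem 2]{DI} therefore gives
\begin{equation}\label{LS}
\sum_{t_j\le R}\frac{F(j)^2}{L(1,\Sym^2\phi_j)}\ll R^2\,\EE F^2\qquad\text{if } N\le R^{3/2}.
\end{equation}

\subsection{Rankin--Selberg theory and Watson's formula}\label{ss-watson}
If $\phi_j$ is odd, then both $\langle\phi^2,\phi_j\rangle$ and $L_j$ vanish. If $\phi_j$ is even, Watson's formula \cite{W} expresses $|\langle\phi^2,\phi_j\rangle|^2$ as a positive absolute constant times
\[
\cR_j\,\frac{|\Gamma(\frac14+\frac{it_j}2)|^4\prod_\pm|\Gamma(\frac14+\frac{i(2T\pm t_j)}2)|^2}{|\Gamma(\frac12+iT)|^4\,|\Gamma(\frac12+it_j)|^2}.
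\]
So $\cR_j\ge0$, and Stirling's formula gives
\begin{equation}\label{watson}
|\langle\phi^2,\phi_j\rangle|^2\ll\frac{\cR_j}{t_jT}\qquad(t_j\le T).
\end{equation}
Let $E_t=E(\cdot,\frac12+it)$ be the Eisenstein series. For $|t|\le T$, unfolding, Stirling's formula and GLH give
\begin{equation}\label{RS}
|\langle\phi^2,E_t\rangle|^2\ll\frac{|\zeta(\frac12+it)L(\frac12+it,\Sym^2\phi)|^2}{(1+|t|)\,T\,|\zeta(1+2it)|^2L(1,\Sym^2\phi)^2}\ll\frac{T^{-1+\eps}}{1+|t|}.
\end{equation}

\subsection{Fermi coordinates and microlocal QUE}
In the coordinates $z(s,r)$ the metric is $\mathrm{d}r^2+\cosh^2r\dd s^2$, and $\Re z/\Im z=\sinh r$. For $g\in\mathcal G$ put
\[
u(s,r)=\sqrt{\cosh r}\;\phi(gz(s,r)).
\]
Then $u^2\dd s\dd r=\phi^2\dd\mu$, and the eigenvalue equation becomes
\begin{equation}\label{PDE}
u_{rr}+\frac{u_{ss}-u/4}{\cosh^2r}+T^2u=0.
\end{equation}

We need QUE in phase space. See \cite[Chapters 4 and 5]{Zw} for the terminology.

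\begin{lemma}[\cite{Li,So2}]\label{lem-QUE}
Let $A$ be a semiclassical pseudodifferential operator on $\RR^2$ with parameter $1/T$. Suppose that its kernel has fixed compact support and that its symbol is bounded together with all derivatives. If $a(s,r,\sigma_s,\sigma_r)$ is the principal symbol, then as $T\to\infty$,
\[
\langle Au,u\rangle_{L^2(\RR^2)}\longrightarrow\frac3\pi\iint\frac1{2\pi}\int_0^{2\pi}a(s,r,\cosh r\cos\theta,\sin\theta)\dd\theta\,\cosh r\dd s\dd r,
\]
uniformly for $g\in\mathcal G$.
\end{lemma}

For fixed $g$ and compactly supported $a$, this says that the microlocal lifts of $\phi$ converge to the Liouville measure. The restriction on the support of $a$ can be dropped because $T^{-1}\nabla u$ is locally bounded in $L^2$. The convergence is uniform because the principal symbol transported to $\HH$ depends continuously on $g$, and the norm of such an operator is at most the supremum of its principal symbol plus $o(1)$.

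\section{The proof of Theorem \ref{thm-smooth}}\label{sec3}

In this section we assume Theorem \ref{thm-moment} and take $\delta$ from it. Let $w_0\le w\le1$. Unfolding and Parseval's identity give
\begin{equation}\label{parseval}
\int_\HH\psi\,\phi^2\dd\mu=\frac3\pi\int_\HH\psi\dd\mu+\sum_j\langle\phi^2,\phi_j\rangle\langle\phi_j,\Psi\rangle+\frac1{4\pi}\int_\RR\langle\phi^2,E_t\rangle\langle E_t,\Psi\rangle\dd t.
\end{equation}

\subsection{Truncation}
The support of $\psi$ lies in a fixed compact set, so the sum in \eqref{psi} has a bounded number of nonzero terms at each point. Hence for every integer $k\ge0$,
\begin{equation}\label{sobolev}
\|\Delta^k\Psi\|_{L^2(\XX)}\ll\|\Delta^k\psi\|_{L^2(\HH)}\ll_kw^{-1/2-2k}.
\end{equation}
We also have the crude bound $\|\phi^2\|_2\le\|\phi\|_\infty\ll T$ (see \cite{IS}). Since $w\ge T^{-3/5}$, the Cauchy--Schwarz inequality and \eqref{sobolev} with $k$ large show that spectral parameters exceeding $T^{2/3}$ contribute $O(T^{-1})$ to \eqref{parseval}.

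\subsection{The contribution of the continuous spectrum}
By \eqref{RS} and \eqref{sobolev}, the integral over $|t|\le T^{2/3}$ is $\ll T^{-1/2+\eps}w^{-1/2}\ll T^{-1/4+\eps}$.

\subsection{The contribution of the discrete spectrum}
Let $R$ run over the numbers $2^{-i}T^{2/3}\ge1$ with $i\ge0$, and put
\[
B(R)=\sum_{R/2<t_j\le R}|\langle\phi^2,\phi_j\rangle\langle\phi_j,\Psi\rangle|.
\]
By \eqref{sobolev} with $k=0,1$,
\begin{equation}\label{block}
\sum_{R/2<t_j\le R}|\langle\Psi,\phi_j\rangle|^2\ll w^{-1}(1+Rw)^{-4}.
\end{equation}
Combining this with \eqref{GLH}, \eqref{watson} and Weyl's law, we get
\[
B(R)\ll T^\eps\Big(\frac R{Tw}\Big)^{1/2}(1+Rw)^{-2}.
\]
If $w\ge T^{-2/5}$, the sum over all $R$ is $\ll T^\eps(Tw^2)^{-1/2}\ll T^{-1/10+\eps}$, and we are done.

Suppose now that $w\le T^{-2/5}$. The blocks with $R<T^{1/3}$ contribute $O(T^{-1/12+\eps})$. For the other blocks we apply \eqref{watson}, followed either by \eqref{mixed} or by \eqref{first} and \eqref{block}. This gives
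\begin{align*}
B(R)&\ll\Big(\frac R{Tw}\Big)^{1/2}\min\Big\{(\log T)^{-5\delta},\frac{(\log T)^\eps}{(1+Rw)^2}\Big\}\\
&\ll\frac{(\log T)^{-5\delta/2+\eps}}{(Tw^2)^{1/2}}\cdot\frac{(Rw)^{1/2}}{1+Rw}.
\end{align*}
The last factor has a bounded sum over $R$, and $(Tw^2)^{-1/2}\le(\log T)^\delta$. These blocks therefore contribute $O((\log T)^{-\delta})$. This proves Theorem \ref{thm-smooth}.\qed

\section{The proofs of Theorems \ref{thm-tube} and \ref{thm-res}}\label{sec4}

All limits in this section are taken as $T\to\infty$, and they are uniform for $g\in\mathcal G$. Fix a real function $\chi\in C_c^\infty(\RR)$, and put
\[
v(s,r)=\chi(s)u(s,r),\qquad\kappa=\frac3\pi\int_\RR\chi(s)^2\dd s.
\]
Let $\hat v(\xi,r)$ be the unitary Fourier transform of $v$ in the variable $s$. By \eqref{PDE},
\begin{equation}\label{ODE}
\hat v_{rr}+q\hat v=\hat G,\qquad q=T^2-\frac{\xi^2+1/4}{\cosh^2r},\qquad G=\frac{2\chi'u_s+\chi''u}{\cosh^2r}.
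\end{equation}
For a bounded continuous function $m\ge0$ on $\RR$, define
\[
M_m(r)=\int_\RR m\Big(\frac\xi T\Big)|\hat v(\xi,r)|^2\dd\xi,\qquad\overline M_m(h)=\frac1{2h}\int_{-h}^hM_m(r)\dd r,
\]
and let $\nu(m)=\frac1{2\pi}\int_0^{2\pi}m(\cos\theta)\dd\theta$. By Plancherel's formula, $M_1(r)=\int v(s,r)^2\dd s$.

We use Theorem \ref{thm-smooth} in two ways. First, approximating $\chi(s)^2\mathbf 1_{[-1,1]}(r)$ from above and below by smooth functions $f$, we get
\begin{equation}\label{total}
\overline M_1(2w_0)\longrightarrow\kappa.
\end{equation}
Second, for every multi-index $\alpha$ with $|\alpha|\le2$,
\begin{equation}\label{deriv}
\int_{-h}^h\int_{\operatorname{supp}\chi}|\partial^\alpha u|^2\dd s\dd r\ll hT^{2|\alpha|}\qquad(w_0\le h\le1).
\end{equation}
For $\alpha=0$ this is immediate from Theorem \ref{thm-smooth}. For the other $\alpha$, cover the region by discs of radius $1/T$ whose doubles have bounded overlap. After rescaling by $T$, equation \eqref{PDE} is uniformly elliptic with bounded smooth coefficients. The interior estimate on each disc then reduces \eqref{deriv} to the case $\alpha=0$ for a slightly larger tube.

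\subsection{The contribution of transversal frequencies}
For nonnegative $m\in C_c^\infty(-1,1)$ we define the energy
\[
\cE_m(r)=\int_\RR m\Big(\frac\xi T\Big)\Big(|\hat v|^2+\frac{|\hat v_r|^2}q\Big)\dd\xi.
\]

\begin{lemma}\label{lem-trans}
We have $\cE_m(r)\ll_m1$ for $|r|\le1$, and $\cE_m(0)\to2\kappa\nu(m)$. If $h\to0$ and $hT\to\infty$, then $\overline M_m(h)\to\kappa\nu(m)$.
\end{lemma}

\begin{proof}
For $|r|\le1$ and $\xi/T\in\operatorname{supp}m$ we have $q\asymp T^2$ and $(1/q)_r\ll T^{-2}$. By \eqref{ODE},
\[
\cE_m'(r)=\int m\Big(\frac\xi T\Big)\Big(\frac{2\Re(\overline{\hat v_r}\,\hat G)}q+\Big(\frac1q\Big)_r|\hat v_r|^2\Big)\dd\xi.
\]
Plancherel's formula and \eqref{deriv} give $\int_{-h}^h|\cE_m'|\dd r\ll h$ for $w_0\le h\le1$, and also $\int_{-1}^1\cE_m\dd r\ll1$. Therefore
\begin{equation}\label{energy}
\cE_m(r)\ll1,\qquad\cE_m(r)=\cE_m(0)+O(|r|+w_0)\qquad(|r|\le1).
\end{equation}

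Next let $J(r)=\int m(\xi/T)\,q^{-1}\Re(\overline{\hat v}\,\hat v_r)\dd\xi$. Then $J(r)\ll\cE_m(r)/T\ll1/T$, and
\[
J'=\cE_m-2M_m+\int m\Big(\frac\xi T\Big)\Big(\frac{\Re(\overline{\hat v}\,\hat G)}q+\Big(\frac1q\Big)_r\Re(\overline{\hat v}\,\hat v_r)\Big)\dd\xi.
\]
By \eqref{deriv} with $h=1$, the last term has norm $O(1/T)$ in $L^1[-1,1]$. Averaging over $[-h,h]$ and using \eqref{energy}, we obtain
\begin{equation}\label{equipart}
\overline M_m(h)=\frac12\cE_m(0)+O\Big(h+w_0+\frac1{hT}\Big)\qquad(0<h\le1).
\end{equation}

Now fix $h$. We apply Lemma \ref{lem-QUE} to the operators $b(r)\chi(s)\,m(-iT^{-1}\partial_s)\,\chi(s)$, where $b\in C_c^\infty(\RR)$ approximates $\mathbf 1_{[-h,h]}$ from above or below. Since $M_m\ge0$, it follows that
\[
\overline M_m(h)\longrightarrow\frac\kappa{2h}\int_{-h}^h\frac1{2\pi}\int_0^{2\pi}m(\cosh r\cos\theta)\dd\theta\,\cosh r\dd r=\kappa\nu(m)+O(h).
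\]
As $h$ can be arbitrarily small, \eqref{equipart} shows that $\cE_m(0)\to2\kappa\nu(m)$. The last assertion follows from a second use of \eqref{equipart}.
\end{proof}

\subsection{The contribution of tangential frequencies}

\begin{lemma}\label{lem-ode}
Let $q_0\in\RR$ and $h>0$. If $y''+q_0y=F$ on $[-h,h]$, then
\[
|y(0)|^2\ll h^{-1}\|y\|_{L^2[-h,h]}^2+h^3\|F\|_{L^2[-h,h]}^2,
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
There is a particular solution $y_1$ with $\sup|y_1|\ll h\|F\|_1\ll h^{3/2}\|F\|_2$. If $q_0\ge0$, take
\begin{equation}\label{duhamel}
y_1(r)=\int_0^r\frac{\sin(\sqrt{q_0}(r-t))}{\sqrt{q_0}}F(t)\dd t,
\end{equation}
where the kernel is $r-t$ for $q_0=0$. If $q_0<0$, take the solution that vanishes at $\pm h$. By the maximum principle its Green function is dominated by the one for $q_0=0$, which is $O(h)$.

The function $y_2=y-y_1$ solves the homogeneous equation. Its even part is $y_2(0)\cos(\sqrt{q_0}\,r)$, with a hyperbolic cosine if $q_0<0$. The mean of $\cos^2(\sqrt{q_0}\,r)$ over $[-h,h]$ is always at least $\frac14$. Hence $|y_2(0)|^2\le2h^{-1}\|y_2\|_2^2$, and the lemma follows.
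\end{proof}

\begin{proposition}\label{prop-tang}
Let $m\in C_c^\infty(-1,1)$ with $0\le m\le1$. Then
\[
\limsup_{T\to\infty}\ \sup_{|r|\le w_0}M_{1-m}(r)\ll\kappa(1-\nu(m)),
\]
with an absolute implied constant.
\end{proposition}

\begin{proof}
Put
\begin{equation}\label{flat}
F=v_{rr}+v_{ss}+T^2v=G+(\tanh r)^2v_{ss}+\frac v{4\cosh^2r}.
\end{equation}
By \eqref{deriv},
\begin{equation}\label{small}
w_0^3\int_{-2w_0}^{2w_0}\int_\RR F^2\dd s\dd r\ll w_0^4(T^2+w_0^4T^4)\ll(\log T)^{-4\delta}.
\end{equation}
This is where we need $w_0=o(T^{-1/2})$. For $|r|\le w_0$, apply Lemma \ref{lem-ode} to $\hat v(\xi,\cdot)$ on $[r-w_0,r+w_0]$, with $q_0=T^2-\xi^2$. Multiplying by $1-m(\xi/T)$ and integrating over $\xi$, we get
\[
M_{1-m}(r)\ll\overline M_{1-m}(2w_0)+o(1).
\]
By \eqref{total} and Lemma \ref{lem-trans}, $\overline M_{1-m}(2w_0)\to\kappa(1-\nu(m))$.
\end{proof}

The measure $\nu$ has no atoms at $\pm1$, so $1-\nu(m)$ can be made as small as we please.

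\subsection{Completion of the proofs}
Take $\mathcal G=\{g:gi\in\Omega\}$. Every segment $\ell\subset\Omega$ has the form $\{gz(s,0):0\le s\le|\ell|\}$ with $g\in\mathcal G$, and then
\[
\cT_w(\ell)=\{gz(s,r):0\le s\le|\ell|,\ |r|\le w\}.
\]
By compactness it is enough to prove both theorems along sequences for which $|\ell|$ converges. Along such a sequence, $\mathbf 1_{[0,|\ell|]}$ eventually lies between two fixed functions of the form $\chi^2$ whose integrals are as close as we wish.

\begin{proof}[Proof of Theorem \ref{thm-tube}]
If $w\ge w_0$, we approximate the indicator function of $[0,|\ell|]\times[-1,1]$ from above and below and apply Theorem \ref{thm-smooth}. Suppose that $w<w_0$ and $wT\to\infty$. By Lemma \ref{lem-trans} and Proposition \ref{prop-tang},
\[
\overline M_1(w)=\overline M_m(w)+\overline M_{1-m}(w)=\kappa+O\big(\kappa(1-\nu(m))\big)+o(1).
\]
Letting $\nu(m)\to1$, we get $\overline M_1(w)\to\kappa$. This means that
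\[
\frac1{2w}\int_{|r|\le w}\chi(s)^2\phi^2\dd\mu\longrightarrow\frac3\pi\int\chi(s)^2\dd s.
\]
The theorem follows, since $\mu(\cT_w(\ell))\sim2w|\ell|$ and $|\ell|\ge c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-res}]
We have
\[
\int\chi(s)^2\phi(gz(s,0))^2\dd s=M_1(0)\le\cE_m(0)+M_{1-m}(0).
\]
By Lemma \ref{lem-trans} and Proposition \ref{prop-tang}, letting $\nu(m)\to1$, we get $\limsup M_1(0)\le2\kappa$. This is the upper bound. If $\phi$ is even and $\ell$ lies on the imaginary axis, we may take $g$ diagonal. Then $v$ is even in $r$, so $M_1(0)\ge M_m(0)=\cE_m(0)$. Hence $\liminf M_1(0)\ge2\kappa$.
\end{proof}

\section{Mixed moments of $L$-functions and periods}\label{sec5}

We now prove Theorem \ref{thm-moment}. Throughout this section we assume GRH, and $T^{1/3}\le R\le T^{2/3}$. We put
\[
\LL=\log\log T,\qquad x_0=(\log T)^2,\qquad x_1=T^{1/\LL^2}.
\]
Then $\sum_{x_0<p\le x_1}1/p=\LL+O(\log\LL)$.

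\subsection{Sums over primes}

\begin{lemma}\label{lem-primes}
Let $t_j\le R$.
\begin{enumerate}
\item[(i)] For $x\ge2$ we have $\sum_{p\le x}\beta_p^8\log p\ll x+\sqrt x\log T$.
\item[(ii)] We have $\sum_{x_0<p\le x}c_p/p\ll1$ uniformly in $x$, if $c_p$ is any one of
\[
\lambda(p)^2-1,\qquad\lambda(p)^4-2,\qquad\lambda(p)^6-5,\qquad a(p^2)^2a_j(p^2)+2.
\]
\item[(iii)] We have $L(1,\Sym^2\phi)\asymp\exp\big(\sum_{p\le x_0}(\lambda(p)^2-1)/p\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L(s,\Pi)$ be a standard or Rankin--Selberg $L$-function formed from the symmetric powers of $\phi$ and $\phi_j$ up to the fourth. Its analytic conductor is $T^{O(1)}$, and it is tempered at infinity. Write $-\frac{L'}L(s,\Pi)=\sum\Lambda_\Pi(n)n^{-s}$, and let $r_\Pi\in\{0,1\}$ be the order of the pole at $s=1$. For smooth $\varphi$ supported in $[1,4]$, the explicit formula under GRH \cite[Chapter 5]{IK} gives
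\begin{equation}\label{explicit}
\sum_n\big(\Lambda_\Pi(n)-r_\Pi\Lambda(n)\big)\varphi\Big(\frac nt\Big)\ll\sqrt t\log T\qquad(t\ge1).
\end{equation}
The implied constant depends only on bounds for finitely many derivatives of $\varphi$.

For $\Pi=\Sym^4\phi\times\Sym^4\phi$ we have $\Lambda_\Pi\ge0$ and $\Lambda_\Pi(p)=\lambda(p^4)^2\log p$, and the same holds for $\phi_j$. Since $\beta_p^8\ll1+\lambda(p^4)^2+\lambda_j(p^4)^2$, summing \eqref{explicit} over dyadic $t$ proves (i).

For (ii), the Hecke relations give
\begin{gather*}
\lambda(p)^2-1=\lambda(p^2),\qquad\lambda(p)^4-2=\lambda(p^4)+3\lambda(p^2),\\
\lambda(p)^6-5=\big(\lambda(p^3)^2-1\big)+4\lambda(p^4)+8\lambda(p^2),\\
a(p^2)^2a_j(p^2)+2=\big(\lambda(p^4)-\lambda(p^2)+2\big)\lambda_j(p^2)-\lambda(p^4)+\lambda(p^2).
\end{gather*}
So we may take $c_p=\Lambda_\Pi(p)/\log p-r_\Pi$, where $\Pi$ is one of
\[
\Sym^2\phi,\quad\Sym^4\phi,\quad\Sym^3\phi\times\Sym^3\phi,\quad\Sym^k\phi\times\Sym^2\phi_j\ \ (k=0,2,4).
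\]
Only the third has a pole, because $t_j\ne T$. In each case $\Lambda_\Pi(p^m)\ll\beta_p^{6m}\log p$.

We sum $(\Lambda_\Pi(n)-r_\Pi\Lambda(n))/(n\log n)$ against the members of a smooth dyadic partition of unity with $x_0\le t\le x$. By \eqref{explicit} the total is $\ll\sum_tt^{-1/2}\log T\ll1$. On the primes, passing to the sharp cutoff $x_0<p\le x$ costs $O(1)$ by (i). The powers $p^m$ with $m\ge3$ contribute $\ll\sum p^{-22m/64}\ll1$ by \eqref{KS}. The squares have $p\ge\log T$, and by \eqref{KS} and (i) they contribute $\ll\sum_{p\ge\log T}\beta_p^8p^{-25/16}\ll1$. This proves (ii).

Finally, \eqref{KS} gives $\log L(s,\Sym^2\phi)=\sum_p(\lambda(p)^2-1)p^{-s}+O(1)$ for $s>1$. The primes $p>x_0$ contribute $O(1)$ by (ii) and partial summation. Letting $s\to1$ proves (iii).
\end{proof}

We separate the two weights in \eqref{mixed} by means of the primes
\[
\mathcal Q=\{x_0<p\le x_1:\lambda(p)^2\ge9/4\}.
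\]
Put
\[
H=\sum_{p\in\mathcal Q}\frac1p,\qquad S(j)=\sum_{p\in\mathcal Q}\frac{\lambda_j(p)}{\sqrt p},\qquad\tau=\frac{17}8H.
\]
By Lemma \ref{lem-primes} and H\"older's inequality,
\[
\frac\LL3\le\sum_{x_0<p\le x_1}\frac{\lambda(p)^6-\frac94\lambda(p)^4}p\le\sum_{p\in\mathcal Q}\frac{\lambda(p)^6}p\le H^{1/4}\Big(\sum_{x_0<p\le x_1}\frac{\lambda(p)^8}p\Big)^{3/4}\ll H^{1/4}\LL^{3/4}.
\]
Thus there is an absolute constant $c_0>0$ such that
\begin{equation}\label{H}
c_0\LL\le H\le\LL.
\end{equation}

\subsection{Central values of $L$-functions}
Let $\omega_x(n)=n^{-1/\log x}\max(0,1-\log n/\log x)$. This function of $n$ is nonincreasing, and $0\le1-\omega_x(n)\le2\log n/\log x$. Chandee's form of Soundararajan's inequality \cite[Theorem 2.1]{Ch} gives, for $t_j\le R$ and $10\le x\le T$,
\begin{equation}\label{chandee}
\log L_j\le\sum_p\sum_{m\ge1}\frac{a(p^m)^2a_j(p^m)}{mp^{m/2}}\,\omega_x(p^m)+O\Big(\frac{\log T}{\log x}\Big).
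\end{equation}

Without the Ramanujan conjecture the primes $p\le x_0$ may contribute a power of $\log T$ to \eqref{chandee}. The next lemma absorbs them into a weight. The weight is a truncated exponential, as in the work of Harper \cite{Ha} and Radziwi{\l}{\l}--Soundararajan \cite{RS}.

\begin{lemma}\label{lem-weight}
There are a set $\mathcal J\subset\{j:t_j\le R\}$, numbers $W_j,L_j^*\ge0$, and an absolute constant $C\ge1$ with the following properties.
\begin{enumerate}
\item[(a)] We have $\sum_{t_j\le R,\ j\notin\mathcal J}\cR_j\ll R^2T^{-1/1000}$.
\item[(b)] For $j\in\mathcal J$ we have $\cR_j\le4W_jL_j^*$, and for $10\le x\le T$,
\[
\log L_j^*\le\sum_{x_0<p\le x}\frac{\lambda(p)^2\omega_x(p)\lambda_j(p)}{\sqrt p}-\log\log x+\log\LL+C\frac{\log T}{\log x}.
\]
\item[(c)] Let $P(j)=\sum_{x_0<p\le x}b_p\lambda_j(p)/\sqrt p$ with real $b_p$, and let $\sigma^2=\sum b_p^2/p$. If $k\ge0$ is an integer with $x^k\le T^{1/3}$, then
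\[
\sum_{t_j\le R}W_jP(j)^{2k}\ll R^2\frac{(2k)!}{2^kk!}\sigma^{2k}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $1\le m\le5$ and $t\le x_0$, put
\[
Y_{m,t}(j)=\sum_{p\le t}\frac{a(p^m)^2a_j(p^m)}{mp^{m/2}},\qquad Y(j)=\sum_{m=1}^5Y_{m,x_0}(j).
\]
Let $\Theta=(\log T)^{31/32}$. We define $\mathcal J$ by the conditions $t_j\le R$ and $|Y_{m,t}(j)|\le\Theta$ for all such $m$ and $t$.

In the random model $a_j(p^m)$ becomes $2\cos m\theta_p$. This has mean $-1$ for $m=2$ and mean $0$ otherwise. By \eqref{KS},
\begin{equation}\label{coeff}
a(p^m)^2p^{-m/2}\le4p^{-9m/32},\qquad\sum_{p\le x_0}p^{-9/16}\ll(\log T)^{7/8}.
\end{equation}
Take $k=\lfloor\log T/(30\LL)\rfloor$, so that $x_0^{5k}\le T^{1/3}$. Symmetrization and Khintchine's inequality give
\[
\big(\EE\,Y_{m,t}^{2k}\big)^{1/2k}\ll k^{1/2}(\log T)^{7/16}+(\log T)^{7/8}=o\big((\log T)^{15/16}\big).
\]
Applying \eqref{LS} to $Y_{m,t}^k$ and summing over $m$ and over integers $t\le x_0$, we get
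\[
\sum_{t_j\le R,\ j\notin\mathcal J}\frac1{L(1,\Sym^2\phi_j)}\ll R^2x_0(\log T)^{-k/16}\ll R^2T^{-1/500}.
\]
Since $L_j/L(1,\Sym^2\phi)^2\ll T^\eps$, this proves (a).

Put $L_j^*=L_je^{-Y(j)}$ and let $j\in\mathcal J$. We go through the terms of \eqref{chandee}.
\begin{itemize}
\item By partial summation, the terms with $p\le x_0$ and $m\le5$ add up to $Y(j)+O(\Theta\log x_0/\log x)$. The error is $O(\log T/\log x)$.
\item The terms with $m\ge6$ contribute $\ll\sum p^{-11m/64}\ll1$.
\item The terms with $p>x_0$ and $3\le m\le5$ contribute $\ll\sum_{p>x_0}\beta_p^8p^{-89/64}\ll1$, by \eqref{KS} and Lemma \ref{lem-primes}(i).
\item By Lemma \ref{lem-primes}(ii) and partial summation, the terms with $p>x_0$ and $m=2$ contribute
\[
-\sum_{p>x_0}\frac{\omega_x(p^2)}p+O(1)\le-\log\log x+\log\LL+O(1).
\]
\end{itemize}
This proves the inequality for $\log L_j^*$ in (b).

Now let $\mu_0=\sum_{p\le x_0}a(p^2)^2/(2p)$ and $Z=Y+\mu_0$, so that $\EE Z=0$. With $K=\lceil100\Theta\rceil$, define
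\[
D(j)=\sum_{i=0}^K\frac{(Z(j)/2)^i}{i!},\qquad W_j=\frac{e^{-\mu_0}D(j)^2}{L(1,\Sym^2\phi)^2L(1,\Sym^2\phi_j)}.
\]
For $j\in\mathcal J$ we have $|Z(j)|\le6\Theta$ by \eqref{coeff}. Hence $|e^{Z(j)/2}-D(j)|\le e^{-K}\le\frac12e^{Z(j)/2}$, and so $e^{Y(j)}\le4e^{-\mu_0}D(j)^2$. This completes the proof of (b).

Write $Z=\sum_{p\le x_0}Z_p$, where the $Z_p$ are independent and have mean zero in the model. The part of $Z_p$ coming from the exponent $m$ is $O(p^{-9m/32})$, and it is multiplied by $(-1)^m$ under the symmetry $\theta_p\mapsto\pi-\theta_p$. Taylor's formula therefore gives
\[
\EE\,e^{\pm Z_p}=1+\frac{\lambda(p)^4}{2p}+O(p^{-9/8}).
\]
We have $D^2\le e^Z+e^{-Z}$ and $a(p^2)=\lambda(p)^2-2$. By Lemma \ref{lem-primes}(iii),
\[
e^{-\mu_0}\,\EE D^2\ll\exp\Big(\sum_{p\le x_0}\frac{\lambda(p)^4-(\lambda(p)^2-2)^2}{2p}\Big)\asymp L(1,\Sym^2\phi)^2.
\]
The polynomial $DP^k$ has length at most $x_0^{5K}x^k\le T^{1/3+o(1)}$, so \eqref{LS} applies to it. Since $D$ and $P$ involve different primes, $\EE(D^2P^{2k})=\EE D^2\cdot\EE P^{2k}$. The odd moments of $2\cos\theta_p$ vanish, and its even moments $\frac{(2i)!}{i!(i+1)!}$ are at most those of a standard Gaussian. Hence $\EE P^{2k}\le\frac{(2k)!}{2^kk!}\sigma^{2k}$, and (c) follows.
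\end{proof}

Since $(2k)!/(2^kk!)\le k^k$, part (c) gives the tail bound
\begin{equation}\label{tail}
\sum_{t_j\le R,\ |P(j)|>V}W_j\ll R^2\Big(\frac{k\sigma^2}{V^2}\Big)^k\qquad(k\ge1,\ x^k\le T^{1/3}).
\end{equation}

\subsection{The weight of the $L$-values}

\begin{proposition}\label{prop-L}
We have
\[
\sum_{t_j\le R}\cR_j\ll R^2(\log T)^\eps,\qquad\sum_{t_j\le R,\ S(j)\le\tau}\cR_j\ll R^2(\log T)^\eps e^{-H/128}.
\]
\end{proposition}

\begin{proof}
Put $b=0$ for the first sum and $b=1/8$ for the second. In both cases $bS(j)\le b\tau$ for every $j$ in the sum. By Lemma \ref{lem-weight} we may restrict to $j\in\mathcal J$ and replace $\cR_j$ by $W_jL_j^*$. By \eqref{H}, errors of size $O(R^2/\log T)$ are acceptable. The \emph{weight} of a set of indices will mean the sum of $W_j$ over it.

\emph{Large values.} Let $B\ge1$ be a large absolute constant. Suppose that $V\ge B\LL$ and $\log L_j^*>V$, and put $x=T^{4C/V}$. Then $x\ge10$, for otherwise Lemma \ref{lem-weight}(b) at $x=10$ would give $\log L_j^*\le V/4+\log\LL$. So the sum over primes in Lemma \ref{lem-weight}(b) exceeds $V/2$. For this sum $\sigma^2\le3\LL$, by Lemma \ref{lem-primes}(ii). Taking $k=\lfloor V/(12C)\rfloor$ in \eqref{tail}, we find that these $j$ have weight
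\[
\ll R^2(\LL/V)^k\le R^2B^{-k}\le R^2e^{-2V}
\]
if $B$ is large enough. Summing over $V=B\LL,B\LL+1,\dots$, we see that the $j$ with $L_j^*>(\log T)^B$ contribute $O(R^2(\log T)^{-B})$. From now on $L_j^*\le(\log T)^B$.

\emph{Typical values.} Fix a small $\eta>0$ and take $x=T^{1/(\eta\LL)}$. Lemma \ref{lem-weight}(b) gives
\begin{equation}\label{typical}
\log L_j^*\le b\tau+P_1(j)+P_2(j)-\LL+2C\eta\LL,
\end{equation}
where
\[
P_1(j)=\sum_{x_0<p\le x_1}\frac{\lambda(p)^2\omega_x(p)\lambda_j(p)}{\sqrt p}-bS(j),\qquad P_2(j)=\sum_{x_1<p\le x}\frac{\lambda(p)^2\omega_x(p)\lambda_j(p)}{\sqrt p}.
\]
For $p\in\mathcal Q$ we have $\lambda(p)^2\omega_x(p)\ge\frac94-O(1/\LL)$. By Lemma \ref{lem-primes}(ii), the quantities $\sigma^2$ attached to $P_1$ and $P_2$ satisfy
\begin{equation}\label{var}
\sigma_1^2\le2\LL+\Big(b^2-\frac{9b}2\Big)H+O(1)\le3\LL,\qquad\sigma_2^2\ll\log\LL.
\end{equation}
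By \eqref{tail} with $k=\lfloor\eta\LL/3\rfloor$, the $j$ with $|P_2(j)|>\eta\LL$ have weight $\ll_\eta R^2(\log T)^{-B-1}$. By \eqref{tail} with $k=\lfloor\LL\rfloor$, the same holds for the $j$ with $|P_1(j)|>B'\LL$, if $B'$ is a large constant. Both sets make an acceptable contribution.

For the remaining $j$, put $K'=\lceil B'\LL\rceil$. The terms of the series for $\cosh P_1(j)$ decrease by a factor of at least $4$ beyond the index $K'$. Hence
\[
e^{P_1(j)}\ll\sum_{k=0}^{K'}\frac{P_1(j)^{2k}}{(2k)!}.
\]
As $x_1^{K'}\le T^{1/3}$, Lemma \ref{lem-weight}(c) shows that the sum of $W_je^{P_1(j)}$ over these $j$ is $\ll R^2e^{\sigma_1^2/2}$. By \eqref{typical} and \eqref{var}, they contribute
\[
\ll R^2(\log T)^{(2C+1)\eta}\exp\Big(\Big(\frac{b^2}2-\frac b8\Big)H\Big).
\]
Since $\eta$ is arbitrary, both bounds follow.
\end{proof}

\subsection{Hecke returns of a tube}
Counts of the following kind appear in Iwaniec--Sarnak \cite{IS}, Bourgain--Lindenstrauss \cite{BL} and Marshall \cite{Ma}. We cannot afford the factor $n^\eps$ that they usually contain. Let $\varrho$ be the multiplicative function with $\varrho(p^e)=(e+1)p^{e-1}$ for $e\ge1$. The value that matters is $\varrho(p)=2$.

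\begin{lemma}\label{lem-returns}
If $w$ is sufficiently small and $n\le w^{-1/4}$, then uniformly for $g\in\mathcal G$,
\[
0\le\langle\He_n\Psi,\Psi\rangle\ll\frac{\varrho(n)}{w\sqrt n}.
\]
\end{lemma}

\begin{proof}
Suppose that $f$ is supported in $[-A,A]^2$, and let $\cT=\{z(s,r):|s|\le A,\ |r|\le Aw\}$. For a matrix $\gamma$ write $\tilde\gamma=n^{-1/2}g^{-1}\gamma g$. Unfolding gives
\[
\langle\He_n\Psi,\Psi\rangle=\frac1{2\sqrt n}\sum_{\gamma\in M_n}\int_\HH\psi(z)\psi(\gamma z)\dd\mu\ll\frac1{w^2\sqrt n}\sum_{\gamma\in M_n}\mu(\cT\cap\tilde\gamma^{-1}\cT).
\]
We must show that the last sum is $O(w\varrho(n))$. We keep only those $\gamma$ for which the intersection is nonempty. Then $\tilde\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ has bounded entries. So $\gamma$ has entries $O(\sqrt n)$, and there are $O(n^2)$ such $\gamma$.

\emph{Transversal returns.} If $z(s,r)\in\cT\cap\tilde\gamma^{-1}\cT$, then $\tilde\gamma(ie^s)$ is within distance $2Aw$ of the imaginary axis. The ratio of its real and imaginary parts is $ace^s+bde^{-s}$. Hence $ace^{2s}+bd\ll w$. Suppose that $|ac|+|bd|\ge w^{1/2}$. Then $|ac|\gg w^{1/2}$, and $s$ is confined to an interval of length $O(w^{1/2})$. These $\gamma$ contribute $O(n^2w^{3/2})=O(w)$.

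\emph{Parallel returns.} Each remaining $\gamma$ contributes $O(w)$ and satisfies $|ac|+|bd|<w^{1/2}$. Since $ad-bc=1$, either
\[
|a|\asymp|d|\asymp1\ \text{ and }\ b,c\ll w^{1/2},\qquad\text{or}\qquad|b|\asymp|c|\asymp1\ \text{ and }\ a,d\ll w^{1/2}.
\]
Let $\mathcal M$ be the set of $\gamma$ of the first kind. We show that $\#\mathcal M\ll\varrho(n)$. For the second kind the argument is the same, with the diagonal and the antidiagonal exchanged.

First, no three elements of $\mathcal M$ lie on an affine line. Otherwise the quadratic function $\det$ would be constant on that line. Taking two of the elements, $\gamma$ and $\gamma+\xi$, we would have $\det(\tilde\gamma+t\tilde\xi)=1$ for all $t$. If $a'$ and $d'$ are the diagonal entries of $\tilde\xi$, this gives $a'd'\ll w$ and $ad'+da'\ll w$. Therefore $a',d'\ll w^{1/2}$. The nonzero integral matrix $\xi$ then has entries $O(\sqrt{nw})$, which is impossible for small $w$.

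Next, every element of $\mathcal M$ has size $O(\sqrt n)$ and lies within $O(\sqrt{nw})$ of the real plane of matrices $g\left(\begin{smallmatrix}*&0\\0&*\end{smallmatrix}\right)g^{-1}$. The exterior product of three elements is thus integral and of size $O(n^{3/2}w^{1/2})=O(w^{1/8})$, so it vanishes. Hence $\mathcal M$ spans a lattice $\mathcal N$ of rank at most $2$. If the rank is at most $1$, then $\#\mathcal M\le2$. Otherwise the restriction of $\det$ to $\mathcal N$ is $n_0Q$, where $Q$ is a primitive integral binary quadratic form and $n_0$ is a positive divisor of $n$.

Write $\gamma\in\mathcal M$ as $k\gamma_0$, with $k\ge1$ and $\gamma_0$ primitive in $\mathcal N$. Then $Q(\gamma_0)=N$, where $N=n/(n_0k^2)$. We label $\gamma$ by $k$ and by the class of $\gamma_0$ in $\mathbb P^1(\ZZ/N\ZZ)$, which is a zero of $Q$. A primitive form has at most two zeros in $\mathbb P^1(\ZZ/p\ZZ)$, and hence at most $2p^{i-1}$ zeros in $\mathbb P^1(\ZZ/p^i\ZZ)$ for $i\ge1$. Summing over $k$, we find that there are at most $\varrho(n/n_0)\le\varrho(n)$ labels.

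It remains to show that each label is used $O(1)$ times. Let
\[
[\gamma,\gamma']=\det(\gamma+\gamma')-\det\gamma-\det\gamma'.
\]
If $\gamma=k\gamma_0$ and $\gamma'=k\gamma_0'$ have the same label, then $\gamma_0'\equiv t\gamma_0\pmod{N\mathcal N}$ for some integer $t$. Therefore
\[
[\gamma,\gamma']\equiv2tn_0k^2Q(\gamma_0)\equiv0\pmod n.
\]
Since $[\gamma,\gamma']\ll n$, it takes $O(1)$ values. For fixed $\gamma$, the linear form $[\gamma,\cdot\,]$ is nonzero on $\mathcal N$, because $[\gamma,\gamma]=2n$. Each value thus confines $\gamma'$ to an affine line, which contains at most two elements of $\mathcal M$.
\end{proof}

\subsection{The weight of the periods}

\begin{proposition}\label{prop-P}
For $0<w\le T^{-2/5}$ and $g\in\mathcal G$ we have
\[
\sum_{S(j)>\tau}|\langle\Psi,\phi_j\rangle|^2\ll w^{-1}\LL^{1/2}e^{-H/768}.
\]
\end{proposition}

\begin{proof}
Let $b=1/48$ and $k=\lfloor b\tau/2\rfloor$, and consider the self-adjoint operator $\mathsf S=b\sum_{p\in\mathcal Q}p^{-1/2}\He_p$. By Bessel's inequality the sum is at most
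\[
(b\tau)^{-2k}\|\mathsf S^k\Psi\|_2^2=(b\tau)^{-2k}\langle\mathsf S^{2k}\Psi,\Psi\rangle.
\]
The operator $\mathsf S^{2k}$ is a linear combination, with nonnegative coefficients, of the $\He_n$ with $n\le x_1^{2k}\le T^{1/\LL}\le w^{-1/4}$. Let $I$ be the linear functional on the abstract Hecke algebra with $I(\He_n)=\varrho(n)/\sqrt n$. Lemma \ref{lem-returns} gives
\[
\langle\mathsf S^{2k}\Psi,\Psi\rangle\ll w^{-1}I(\mathsf S^{2k}).
\]

For $m\ge1$ we have $\He_p^m=\sum_ic_i\He_{p^i}$, where $0\le i\le m$ and $i\equiv m\pmod2$. Here $c_i\ge0$ and $\sum_ic_i(i+1)=2^m$. For each such $i$ we have $\varrho(p^i)p^{-(i+m)/2}\le(i+1)/p$. Hence $p^{-m/2}I(\He_p^m)\le2^m/p$. Since $I$ is multiplicative over distinct primes, the multinomial theorem gives
\[
\frac{I(\mathsf S^{2k})}{(2k)!}\le\prod_{p\in\mathcal Q}\Big(1+\frac{e^{2b}-1}p\Big)\le e^{(2b+3b^2)H}.
\]
By Stirling's formula, $(2k)!\,(b\tau)^{-2k}\ll\LL^{1/2}e^{-b\tau}$. Finally, $2b+3b^2-\frac{17}8b=-\frac1{768}$.
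\end{proof}

\subsection{Proof of Theorem \ref{thm-moment}}
The bound \eqref{first} is contained in Proposition \ref{prop-L}. For \eqref{mixed}, we split the sum according to whether $S(j)\le\tau$ and apply the Cauchy--Schwarz inequality to each part. The sum is at most
\[
\Big(\sum_{t_j\le R,\ S(j)\le\tau}\cR_j\Big)^{1/2}\|\Psi\|_2+\Big(\sum_{t_j\le R}\cR_j\Big)^{1/2}\Big(\sum_{S(j)>\tau}|\langle\Psi,\phi_j\rangle|^2\Big)^{1/2}.
\]
By \eqref{sobolev} and Propositions \ref{prop-L} and \ref{prop-P}, this is $\ll Rw^{-1/2}(\log T)^\eps e^{-H/1536}$. In view of \eqref{H}, we may take $\delta=c_0/10^4$.\qed

\appendix

\section{Remarks on the Planck scale}\label{app}

We show that Theorem \ref{thm-tube} fails when $wT$ stays bounded.

\begin{proposition}
Assume GRH. Fix a segment $\ell$ of the imaginary axis and a number $y>0$, and let $w=y/T$. As $T\to\infty$,
\[
\frac1{\mu(\cT_w(\ell))}\int_{\cT_w(\ell)}\phi^2\dd\mu\longrightarrow\frac3\pi\Big(1\pm\frac1y\int_0^yJ_0(2x)\dd x\Big),
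\]
where the sign is $+$ for even forms and $-$ for odd forms.
\end{proposition}

\begin{proof}
We use the notation of \S\ref{sec4}, with $g$ diagonal. Fix $x\in\RR$ and $m\in C_c^\infty(-1,1)$ with $0\le m\le1$. For $\xi/T\in\operatorname{supp}m$ put $q_0=T^2-\xi^2$, so that $q_0\sim q(\xi,0)$. By \eqref{duhamel}, \eqref{flat} and \eqref{small}, the function $\hat v(\xi,x/T)$ equals
\[
\hat v(\xi,0)\cos\frac{x\sqrt{q_0}}T+\frac{\hat v_r(\xi,0)}{\sqrt{q_0}}\sin\frac{x\sqrt{q_0}}T,
\]
up to an error whose $L^2$-norm over these $\xi$ tends to zero. The second term vanishes for even $\phi$, and the first vanishes for odd $\phi$. Hence
\[
M_m(x/T)=\cE_{m_\pm}(0)+o(1),\qquad m_\pm(\sigma)=m(\sigma)\,\frac{1\pm\cos(2x\sqrt{1-\sigma^2})}2.
\]
We apply Lemma \ref{lem-trans} and Proposition \ref{prop-tang}, and let $\nu(m)\to1$. This gives
\[
M_1(x/T)\longrightarrow\frac\kappa{2\pi}\int_0^{2\pi}\big(1\pm\cos(2x\sin\theta)\big)\dd\theta=\kappa\big(1\pm J_0(2x)\big).
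\]
The same two results show that $M_1(r)$ is bounded for $|r|\le w_0$. We may therefore integrate over $|x|\le y$, and then approximate the indicator function of $\ell$ by functions $\chi^2$.
\end{proof}

The integral $\int_0^yJ_0(2x)\dd x$ is a nonzero analytic function of $y$. So equidistribution fails for arbitrarily large fixed values of $wT$.

\end{document}
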